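\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Alexandrov--Fenchel inequalities for affine and flag quermassintegrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that affine quermassintegrals satisfy Minkowski's second inequality, and its iterates, in every dimension, with equality only for ellipsoids. It follows that the deficit in Petty's projection inequality controls the deficits in all the Milman--Yehudayoff inequalities, including the symmetric Blaschke--Santal\'o inequality. We derive corresponding inequalities for flag quermassintegrals, and show that Hadwiger's harmonic quermassintegrals are log-concave. The main ingredient is a monotonicity theorem for the moments in Busemann's random simplex inequality.
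\end{abstract}

\section{Introduction}

Several Euclidean inequalities for convex bodies have stronger versions that are invariant under affine maps. For an origin-symmetric convex body $K\subseteq\R^n$, Urysohn's inequality is strengthened by the Blaschke--Santal\'o inequality
\begin{equation}\label{BS}
|K||K^\circ|\le\omega_n^2,
\end{equation}
where $\omega_n=|B_2^n|$. For any convex body, the isoperimetric inequality is strengthened by Petty's projection inequality \cite{Pe},
\begin{equation}\label{Petty}
|K|^{n-1}|(\Pi K)^\circ|\le(\omega_n/\omega_{n-1})^n,
\end{equation}
where $h_{\Pi K}(u)=|P_{u^\perp}K|$ for unit vectors $u$.

Lutwak \cite{Lu1} placed both in one family. For $0\le k\le n$ and $s>0$, put
\begin{equation}\label{defA}
A_{k,s}(K)=\left(\int_{G_{n,k}}\Big(\frac{|P_FK|}{\omega_k}\Big)^{-s}dF\right)^{-1/s},
\qquad A_k(K)=A_{k,n}(K).
\end{equation}
Integrals over Grassmannians and flag manifolds are taken with respect to the Haar probability measure. Thus $A_{0,s}=1$ and $A_{n,s}(K)=|K|/\omega_n$. Up to normalization, the $A_{k,1}$ are Hadwiger's harmonic quermassintegrals \cite{Ha}, and the $A_k$ are Lutwak's affine quermassintegrals. Grinberg \cite{Gr} showed that $A_k$ is invariant under volume-preserving affine maps. Lutwak's conjecture that
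\begin{equation}\label{MY}
A_k(K)\ge A_n(K)^{k/n}
\end{equation}
was proved by E.~Milman and Yehudayoff \cite{MY}. The cases $k=1$ and $k=n-1$ are \eqref{BS} and \eqref{Petty}.

\subsection*{Towards Alexandrov--Fenchel inequalities}

Inequality \eqref{MY} compares each affine quermassintegral with the volume. The classical theory also compares quermassintegrals with one another. Write $W_k(K)=V(K[k],B_2^n[n-k])/\omega_n$. By the Alexandrov--Fenchel inequality the sequence $W_0,\dots,W_n$ is log-concave \cite{S}. Reading this from its two ends gives
\begin{equation}\label{classical}
W_k^{1/k}\ge W_l^{1/l}\quad(1\le k<l\le n),\qquad\qquad
W_{n-1}^{\,n-k}\ge W_k\,W_n^{\,n-k-1}.
\end{equation}
The second family consists of Minkowski's second inequality ($k=n-2$) and its iterates.

Lutwak \cite{Lu2} proved the first family for harmonic quermassintegrals and conjectured it for affine ones; see \cite[Problem 9.5]{GarB}. Milman and Yehudayoff \cite{MY} proved $A_{k,s}^{1/k}\ge A_{l,s}^{1/l}$ for $s\le l$, which reaches the affine exponent $s=n$ only when $l=n$. Chen, Li, Xi and Xu \cite{CLXX} then found that the conjecture holds in $\R^3$ but fails in high dimensions. The purpose of this paper is to show that the second family in \eqref{classical} does have an affine version, in every dimension.

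\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $K$ be a convex body in $\R^n$ and $1\le k\le n-2$. Then
\begin{equation}\label{main}
A_{n-1}(K)^{n-k}\ge A_k(K)\,A_n(K)^{n-k-1},
\end{equation}
with equality if and only if $K$ is an ellipsoid. In particular, $A_{n-1}^2\ge A_{n-2}A_n$.
\end{theorem}

For $k=0$, inequality \eqref{main} is Petty's inequality. By \eqref{MY}, each of the other cases is stronger. In terms of the ratios $D_k=A_k/A_n^{k/n}$, the two results combine to
\[
1\le D_k(K)\le D_{n-1}(K)^{n-k}.
\]
For example, when $K$ is origin-symmetric the case $k=1$ reads
\[
\left(\frac{|K|^{n-1}|(\Pi K)^\circ|}{(\omega_n/\omega_{n-1})^n}\right)^{n-1}\le\frac{|K||K^\circ|}{\omega_n^2}.
\]
We know of no earlier sharp inequality between two different $D_k$, $1\le k\le n-1$, that holds in all dimensions.

Dann, Paouris and Pivovarov \cite{DPP} extended affine quermassintegrals to flag manifolds. For ${\bf r}=(i_1,\dots,i_r)$ with $0=i_0<i_1<\dots<i_r<i_{r+1}=n$, they defined
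\[
\Phi_{\bf r}(K)=\left(\int_{F^n_{\bf r}}\prod_{j=1}^r|P_{F_j}K|^{i_{j-1}-i_{j+1}}\,d\xi_{\bf r}\right)^{-\frac1{i_rn}}
\]
and proved that it is invariant under volume-preserving affine maps. Set $\widehat\Phi_{\bf r}(K)=\Phi_{\bf r}(K)/\Phi_{\bf r}(B_2^n)$. On flag manifolds, Theorem~\ref{thm:main} has a version at every level $l$.

\begin{theorem}\label{thm:flag}
Let $K$ be a convex body in $\R^n$, $1\le k\le l-2$ and $l\le n-1$. Then
\[
\widehat\Phi_{(l-1,l)}(K)^{l-k}\ge\widehat\Phi_{(k,l)}(K)\,\widehat\Phi_{(l)}(K)^{l-k-1},
\]
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

On Grassmannians we obtain such inequalities for the same range of exponents as in \cite{MY}.

\begin{theorem}\label{thm:moment}
Let $K$ be a convex body in $\R^n$, $0\le k\le l-2$, $l\le n$ and $0<s\le l$. Then
\[
A_{l-1,s}(K)^{l-k}\ge A_{k,s}(K)\,A_{l,s}(K)^{l-k-1}.
\]
In particular, $A_{k,s}^2\ge A_{k-1,s}A_{k+1,s}$ whenever $1\le k\le n-1$ and $0<s\le k+1$. The harmonic quermassintegrals therefore form a log-concave sequence.
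\end{theorem}

All three theorems rest on a result about random simplices. By a \emph{star body} we mean an origin-symmetric star-shaped set with a positive continuous radial function $\rho_M$. For a star body $M\subseteq\R^d$ and $p\ge0$, let
\begin{equation}\label{defS}
S_p(M)=\left(\frac{\int_{M^d}|\det(x_1,\dots,x_d)|^p\,dx}{\int_{(B_2^d)^d}|\det(x_1,\dots,x_d)|^p\,dx}\right)^{\frac1{d+p}}.
\end{equation}
Then $S_0(M)=|M|/\omega_d$, and $S_p(M)=S_0(M)$ for centered ellipsoids. Busemann's random simplex inequality \cite{Bu} states that $S_1\ge S_0$; see \cite{Gar} for non-convex sets. More generally, $S_p\ge S_0$. We compare the moments with each other.

\begin{theorem}\label{thm:simplex}
Let $M$ be a star body in $\R^d$. Then $S_1(M)\le S_2(M)$, and $p\mapsto S_p(M)$ is non-decreasing on $[2,\infty)$. If $S_k(M)=S_{k+1}(M)$ for some integer $k\ge1$, then $M$ is an ellipsoid.
\end{theorem}

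The derivative of $S_p$ in $p$ is governed by an entropy. We bound this entropy in \S\ref{sec:entropy} by constructing a monotone vector field that need not be a gradient. In \S\ref{sec:monotone} we extend the centro-affine isoperimetric inequality to such fields. Theorem~\ref{thm:simplex} is proved in \S\ref{sec:simplex}. In \S\ref{sec:ineq} we combine it with the classical Alexandrov--Fenchel inequality for $K$ and the centroid body of $(\Pi K)^\circ$. This choice of body comes from the classical link between \eqref{Petty} and the Busemann--Petty centroid inequality \cite{Pe,Lu3}. Theorems~\ref{thm:flag} and \ref{thm:moment} follow in \S\ref{sec:flag}.

We do not settle the general three-index inequality $A_l^{n-k}\ge A_k^{n-l}A_n^{l-k}$. Its case $k=0$ is \eqref{MY} and its case $l=n-1$ is Theorem~\ref{thm:main}; we leave $1\le k<l\le n-2$ open.

\section{Monotone vector fields}\label{sec:monotone}

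Let $d\ge2$, and let $\sigma$ be the uniform probability measure on $S^{d-1}$. Suppose that $W$ is an origin-symmetric convex body of class $C^\infty_+$, with support function $H$ and curvature function $f_W$. The Cauchy--Schwarz inequality and \eqref{BS} give the centro-affine isoperimetric inequality (see \cite{Lu4}):
\begin{equation}\label{centro}
\int\sqrt{f_WH^{1-d}}\,d\sigma\le\Big(\int Hf_W\,d\sigma\int H^{-d}\,d\sigma\Big)^{1/2}=\frac{\sqrt{|W||W^\circ|}}{\omega_d}\le1.
\end{equation}
Since $\det\nabla^2(H^2/2)=H^{d+1}f_W$ on the sphere, this is the case $G=\nabla(H^2/2)$ of the following statement.

\begin{proposition}\label{prop:monotone}
Let $G:\R^d\setminus\{0\}\to\R^d$ be odd, $1$-homogeneous and of class $C^1$. Suppose that $\Sigma=\frac12(DG+DG^{t})$ is positive definite everywhere. Then
\[
\int_{S^{d-1}}\frac{\sqrt{\det\Sigma(x)}}{\ip{x}{G(x)}^{d/2}}\,d\sigma(x)\le1.
\]
\end{proposition}

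We use the solution of the $L_p$-Minkowski problem for $p=d$, due to Chou and Wang \cite{CW}. It states that for every positive even $f\in C^\infty(S^{d-1})$ there are $\lambda>0$ and an origin-symmetric convex body $W$ of class $C^\infty_+$ with
\begin{equation}\label{CW}
f_W=\lambda fH^{d-1}.
\end{equation}
The idea of testing against the Hessian of a solution of a Monge--Amp\`ere equation is familiar from \cite{Tr,Fa}.

\begin{proof}
By Euler's relation, $\ip xG=\ip{\Sigma x}x>0$. The function $\det\Sigma/\ip xG^d$ is positive, even and continuous on the sphere. So it suffices to show that $\int\sqrt f\,d\sigma\le1$ for every smooth positive even $f$ lying below it. Choose $\lambda$ and $W$ as in \eqref{CW}. By \eqref{centro}, it is enough to prove that $\lambda\ge1$.

Let $\Psi=H^2/2$, $J=\det\nabla^2\Psi$ and $T=J(\nabla^2\Psi)^{-1}$. The cofactor matrix $T$ is symmetric, bounded and divergence free away from the origin. It satisfies $T\nabla\Psi=Jx$. Integration by parts gives
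\begin{equation}\label{parts}
\int_{\R^d}\tr(T\Sigma)\,e^{-\Psi}dx=\int_{\R^d}J\ip xG\,e^{-\Psi}dx
=d\int_{\R^d}J\frac{\ip xG}{H^2}\,e^{-\Psi}dx,
\end{equation}
where the last step follows from polar coordinates. On the sphere we have $J=\lambda fH^{2d}$ and $\det\Sigma\ge f\ip xG^d$. The arithmetic-geometric mean inequality yields
\[
\tr(T\Sigma)\ge d\,J\Big(\frac{\det\Sigma}J\Big)^{1/d}\ge d\,\lambda^{-1/d}J\frac{\ip xG}{H^2}.
\]
By homogeneity this holds for all $x\ne0$. Comparing with \eqref{parts}, we get $\lambda\ge1$.
\end{proof}

\section{An entropy inequality}\label{sec:entropy}

Throughout this section,
\[
d\ge2,\qquad p\ge2,\qquad m=d-1,\qquad t=d+p.
\]
Let $f:\R^d\to[0,1]$ be measurable, with bounded support and positive integral. For $x\ne0$, define
\[
\phi(x)=\int|\ip xy|^pf(y)\,dy,\qquad d\pi_x(y)=\frac{|\ip xy|^pf(y)}{\phi(x)}\,dy,
\]
and
\[
\cH_f(x)=\log\phi(x)-t\int\log|\ip xy|\,d\pi_x(y).
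\]
When $f={\bf 1}_{B_2^d}$, the functions $\phi$ and $\cH_f$ are constant on the sphere. We call their values $\phi_0$ and $\cH_0$.

\begin{proposition}\label{prop:entropy}
For every $f$ as above, $\displaystyle\int_{S^{d-1}}e^{\cH_f(x)-\cH_0}\,d\sigma(x)\le1$.
\end{proposition}

\subsection{A weight function}

For the ball and a unit vector $x$, the law of $|\ip xy|$ under $\pi_x$ has density
\[
\gamma(\beta)=\frac{2\omega_m}{\phi_0}\,\beta^p(1-\beta^2)^{m/2},\qquad0\le\beta\le1.
\]
We write $\theta=\beta\frac d{d\beta}$ and $c(\beta)=\frac{1-\beta^2}{(m+2)\beta^2}$. The weight below comes from solving a Stein equation for the beta distribution.

\begin{lemma}\label{lem:weight}
There is $\psi\in C^1[0,1]\cap C^\infty(0,1]$, vanishing at $0$ and positive on $(0,1]$, with the following properties.
\begin{enumerate}
\item[(i)] $0\le\theta\psi\le2\psi$.
\item[(ii)] The functions $w_1=(p-1)\psi\,c\gamma$ and $w_2=(\theta\psi)\,c\gamma$ satisfy
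\begin{equation}\label{weights}
w_1+w_2-\frac1t\Big(\beta\big(w_1+\tfrac{m+2}2w_2\big)\Big)'=\gamma.
\end{equation}
\item[(iii)] $\int_0^1(w_1+w_2)\,d\beta=\int_0^1\psi\gamma\,d\beta=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=(p+1)/2$ and $b=m/2$, so that $a+b=t/2$. Define
\[
g(z)=\frac t2\,z^{-a}(1-z)^{-b}\int_0^z(\kappa-\log r)\,r^{a-1}(1-r)^{b-1}dr,
\]
where $\kappa$ is chosen so that the integral vanishes at $z=1$. The integrand changes sign once, from plus to minus, so $g>0$ on $(0,1)$. Replacing $\int_0^z$ by $-\int_z^1$ shows that $g$ is smooth on $(0,1]$. Moreover,
\[
z(1-z)g'+\big(a-\tfrac t2z\big)g=\tfrac t2(\kappa-\log z).
\]
Hence $g$ and $zg'$ are $O(\log(1/z))$ near $0$. Differentiating once more gives
\begin{equation}\label{geq}
\big(z^{a+1}(1-z)^{b+1}g'\big)'=\tfrac t2\,z^{a-1}(1-z)^b\,(zg-1).
\end{equation}
Set $\psi(\beta)=\beta^2g(\beta^2)$. It has the stated regularity, and \eqref{geq} becomes
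\begin{equation}\label{psieq}
2(p-1)\psi-(1-\beta^2)\theta^2\psi-\big(p-3-(t-2)\beta^2\big)\theta\psi=2t\beta^2.
\end{equation}

(i) Applying $\theta$ to \eqref{psieq}, we find that $u=\theta\psi$ satisfies
\[
2\big(p-1+(t-2)\beta^2\big)u-(1-\beta^2)\theta^2u-(p-3-t\beta^2)\theta u=4t\beta^2.
\]
Since $u(0)=0$, a negative minimum of $u$ would be attained in $(0,1]$. At an interior minimum, $\theta u=0$ and $\theta^2u\ge0$. At a minimum at $\beta=1$, we have $\theta u\le0$ and $p-3-t<0$. In both cases the left-hand side would be negative. Thus $\theta\psi\ge0$, and in particular $\psi(1)>0$.

It follows that $zg$ is non-decreasing. So the right-hand side of \eqref{geq} changes sign at most once, from minus to plus. The function $z^{a+1}(1-z)^{b+1}g'$ vanishes at both endpoints, so $g'\le0$. This is the inequality $\theta\psi\le2\psi$.

(ii) We have $\theta\log(\beta c\gamma)=p-1-\frac{(m+2)\beta^2}{1-\beta^2}$ and $t-p+1=m+2$. With these identities, the left-hand side of \eqref{weights} expands to $\gamma/(2t\beta^2)$ times the left-hand side of \eqref{psieq}.

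(iii) Integrating \eqref{weights} gives $\int(w_1+w_2)=1$. Also
\[
w_1+w_2=\frac{2\omega_m}{(m+2)\phi_0}(1-\beta^2)^{m/2+1}(\beta^{p-1}\psi)',
\]
and an integration by parts gives $\int(w_1+w_2)=\int\psi\gamma$.
\end{proof}

The next lemma is a Hardy-type inequality for this weight.

\begin{lemma}\label{lem:hardy}
Let $\mu$ be continuous on $(0,1]$, with $\mu(\beta)=O(1/\beta)$ and $\int_0^1\mu\gamma\,d\beta=0$. Put $C(\beta)=\int_0^\beta\mu\gamma$. Then
\[
Q(\mu):=\int_0^1\big((p-1)\psi\mu^2\gamma+p\,\psi'C\mu\big)\,d\beta\ge0.
\]
\end{lemma}

\begin{proof}
Let
\[
\eta=\frac C{\beta\gamma},\qquad\alpha=\frac{\theta\psi}\psi\in[0,2],\qquad\chi=\frac{m\beta^2}{1-\beta^2},\qquad\ell=\theta\log(\beta\gamma)=p+1-\chi.
\]
Then $\mu=\theta\eta+\ell\eta$, and the integrand of $Q$ is $\psi\gamma\big((p-1)\mu^2+p\alpha\eta\mu\big)$. Furthermore,
\[
(\psi\ell\beta\gamma\eta^2)'=\psi\gamma\big((\alpha\ell-\theta\chi+\ell^2)\eta^2+2\ell\eta\,\theta\eta\big).
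\]
This derivative has integral zero, because $\eta=O(1/\beta)$ near $0$ and $\eta=O(1-\beta)$ near $1$. Subtracting $p-1$ times it, we obtain
\[
Q(\mu)=\int_0^1\psi\gamma\Big((p-1)(\theta\eta)^2+p\alpha\,\eta\,\theta\eta+\big(\alpha\ell+(p-1)\theta\chi\big)\eta^2\Big)d\beta.
\]
Since $\theta\chi\ge2\chi$ and $2(p-1)\ge2\ge\alpha$, the coefficient of $\eta^2$ is at least $(p+1)\alpha$. Finally $p^2\alpha^2\le2p^2\alpha\le4(p-1)(p+1)\alpha$, so the quadratic form under the integral is non-negative.
\end{proof}

\subsection{Proof of Proposition \ref{prop:entropy}}

\emph{Step 1: reductions.} The function $\cH_f$ is unchanged if we dilate $f$ or replace it by its even part. So we may assume that $f$ is even and supported in $B_2^d$. For such functions, $L^1$-convergence of $f$ implies uniform convergence of $\cH_f$ on the sphere. We may therefore assume that $f=\tilde f\,{\bf 1}_{B_2^d}$, where $\tilde f$ is smooth and even and $0<\tilde f\le1$.

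For $x\ne0$ and $y\in B_2^d$, define $\beta_x(y)\in[0,1]$ by
\begin{equation}\label{rank}
\int_0^{\beta_x(y)}\gamma=\pi_x\big(\{y':|\ip x{y'}|\le|\ip xy|\}\big).
\end{equation}
Under $\pi_x$, the variable $\beta_x$ has density $\gamma$.

If $|x|=1$, then $s=|\ip xy|$ has density $2s^pa_x(s)/\phi(x)$ under $\pi_x$, where
\[
a_x(s)=\int_{x^\perp}f(sx+z)\,dz=(1-s^2)^{m/2}\int_{B_2^d\cap x^\perp}\tilde f\big(sx+\sqrt{1-s^2}\,z\big)\,dz.
\]
The last integral is even in $\sqrt{1-s^2}$, so it is a smooth positive function on $S^{d-1}\times[0,1]$. Hence the distribution functions of $s$ and of $\beta_x$ are both positive smooth multiples of the $(p+1)$-st power of the variable near $0$. Near $1$, their tails are positive smooth multiples of the $(m/2+1)$-st power of the distance to $1$. It follows that $s\mapsto\beta_x$ is a diffeomorphism of $[0,1]$ that depends smoothly on $x$.

\smallskip
\emph{Step 2: the vector field.} Define
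\[
Y(x)=\int\psi(\beta_x(y))\frac y{\ip xy}\,d\pi_x(y),\qquad G(x)=\phi(x)^{2/p}\,Y(x).
\]
By Step 1 and since $p\ge2$, we may differentiate under the integral sign. Thus $G$ is of class $C^1$. It is odd and $1$-homogeneous, and $\ip xG=\phi^{2/p}$ by Lemma~\ref{lem:weight}(iii). Let $\Sigma$ be the symmetric part of $DG$. By Proposition~\ref{prop:monotone}, it suffices to show for each unit vector $x$ that $\Sigma(x)$ is positive definite and
\begin{equation}\label{goal}
\frac{\sqrt{\det\Sigma(x)}}{\ip x{G(x)}^{d/2}}\ge e^{\cH_f(x)-\cH_0}.
\end{equation}

Fix $x\in S^{d-1}$. From now on $\E$ refers to $\pi_x$, and $\beta=\beta_x(y)$. We regard $s=|\ip xy|$ as a function of $\beta$ and set
\[
v=\frac{\theta s}s>0,\qquad\zeta=\log\frac{\phi(x)}{\phi_0}-t\log\frac s\beta.
\]
Both functions are smooth on $[0,1]$, and
\begin{equation}\label{zeta}
\int_0^1\zeta\gamma\,d\beta=\cH_f(x)-\cH_0,\qquad\theta\zeta=t(1-v).
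\end{equation}

\smallskip
\emph{Step 3: the derivative.} Let $\xi$ be orthogonal to $\nabla\phi(x)$, and put
\[
X=\frac{\ip\xi y}{\ip xy},\qquad\mu(\beta)=\E[X\mid\beta],\qquad C(\beta)=\int_0^\beta\mu\gamma.
\]
Then $\E X=0$ and $|X|\le|\xi|/s$, so $\mu$ satisfies the hypotheses of Lemma~\ref{lem:hardy}.

Replace $x$ by $x+\tau\xi$ and differentiate at $\tau=0$. The derivative of $\log|\ip xy|$ is $X$, and that of the logarithm of the density of $\pi_x$ is $pX$. The density of $\log s$ is $\beta\gamma/v$. The right-hand side of \eqref{rank} changes through the measure, through the threshold $|\ip xy|$, and through the values $|\ip x{y'}|$. For $0<s<1$ these contribute $pC$, $\beta\gamma X/v$ and $-\beta\gamma\mu/v$, respectively. Therefore
\[
\frac d{d\tau}\Big|_{\tau=0}\beta_{x+\tau\xi}(y)=\frac{pC}\gamma+\frac\beta v(X-\mu).
\]
Differentiating $\ip{Y(x+\tau\xi)}\xi$ now gives
\begin{align}
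\ip{DY(x)\xi}\xi&=(p-1)\E[\psi X^2]+\E\Big[\psi'X\Big(\frac{pC}\gamma+\frac\beta v(X-\mu)\Big)\Big]\notag\\
&=\int_0^1\Big((p-1)\psi+\frac{\theta\psi}v\Big)\Var(X\mid\beta)\,\gamma\,d\beta+Q(\mu).\label{deriv}
\end{align}
The last term is non-negative by Lemma~\ref{lem:hardy}.

Let $e_1,\dots,e_m$ be an orthonormal basis of $x^\perp$. Choose $\xi_i\in e_i+\R x$ orthogonal to $\nabla\phi(x)$, and let $N$ be the symmetric part of the matrix $(\ip{DY(x)\xi_i}{\xi_j})_{i,j\le m}$. Euler's relation gives $\Sigma x=\frac12\nabla\ip xG=\frac12\nabla\phi^{2/p}$. So in the basis $x,\xi_1,\dots,\xi_m$, which has determinant $\pm1$, the form $\Sigma(x)$ is block diagonal with blocks $\phi^{2/p}$ and $\phi^{2/p}N$. Hence it remains to show that $N$ is positive definite and that $\sqrt{\det N}$ is at least the right-hand side of \eqref{goal}.

Let $Z=P_{x^\perp}y/\ip xy$. Then $\ip{\xi_i}y/\ip xy$ differs from $\ip{e_i}Z$ by a constant. By \eqref{deriv},
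\begin{equation}\label{Nlower}
N\ge\int_0^1\Big((p-1)\psi+\frac{\theta\psi}v\Big)\Cov(Z\mid\beta)\,\gamma\,d\beta
\end{equation}
as quadratic forms. In particular, $N$ is positive definite.

\smallskip
\emph{Step 4: the determinant.} Among densities on $\R^m$ bounded by $1/V$, the determinant of the covariance is smallest for the uniform density on a ball of volume $V$. This is standard: make the covariance scalar by a volume-preserving map, and move mass towards the mean. The smallest value of $(\det\Cov)^{1/m}$ is $\frac1{m+2}(V/\omega_m)^{2/m}$.

Since $f$ is even and $f\le1$, the conditional density of $Z$ given $\beta$ is bounded by $1/V$ with $V=a_x(s)/s^m$. The change of variables $2s^pa_x(s)\,ds/\phi(x)=\gamma\,d\beta$ gives
\[
\frac V{\omega_m}=\frac{(1-\beta^2)^{m/2}}{\beta^m}\cdot\frac{e^\zeta}v,
\qquad\text{so}\qquad
\big(\det\Cov(Z\mid\beta)\big)^{1/m}\ge c(\beta)\Big(\frac{e^\zeta}v\Big)^{2/m}.
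\]
By \eqref{Nlower} and Minkowski's determinant inequality,
\[
(\det N)^{1/m}\ge\int_0^1\Big(w_1+\frac{w_2}v\Big)\Big(\frac{e^\zeta}v\Big)^{2/m}d\beta.
\]
The weights $w_1,w_2$ are non-negative and have total mass one. We apply Jensen's inequality, and then $-\log v\ge1-v=\beta\zeta'/t$:
\begin{align*}
\tfrac12\log\det N&\ge\int_0^1(w_1+w_2)\zeta\,d\beta-\int_0^1\big(w_1+\tfrac{m+2}2w_2\big)\log v\,d\beta\\
&\ge\int_0^1(w_1+w_2)\z\,d\beta+\frac1t\int_0^1\beta\big(w_1+\tfrac{m+2}2w_2\big)\zeta'\,d\beta .
\end{align*}
We integrate the last term by parts; the boundary terms vanish. By \eqref{weights}, the right-hand side equals $\int_0^1\zeta\gamma\,d\beta$. In view of \eqref{zeta}, this proves \eqref{goal} and the proposition. \qed

\section{Random simplices}\label{sec:simplex}

We use the Blaschke--Petkantschin formula \cite[Theorem 7.2.1]{SW}. For $1\le j\le n$ and measurable $F\ge0$,
\begin{equation}\label{BP}
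\int_{(\R^n)^j}F\,dx=c_{n,j}\int_{G_{n,j}}\int_{E^j}F\,|x_1\wedge\dots\wedge x_j|^{n-j}\,dx\,dE.
\end{equation}
For $E\in G_{n,j}$, the quantity $S_p(M\cap E)$ is computed in $E$, that is, with $d=j$ in \eqref{defS}.

\begin{proof}[Proof of Theorem \ref{thm:simplex}]
We first treat $p\ge2$, by induction on $d$. If $d=1$, then $M$ is a symmetric interval and $S_p(M)$ does not depend on $p$.

Let $d\ge2$ and $t=d+p$. Use the notation of \S\ref{sec:entropy} with $f={\bf 1}_M$, and set $R_p(x)=(\phi(x)/\phi_0)^{1/t}$ for $x\in S^{d-1}$. Then
\[
t^2\,\partial_p\log R_p(x)=\cH_0-\cH_f(x).
\]
Apply \eqref{BP} to the first $d-1$ vectors in \eqref{defS}, and integrate in the last vector. Since $t=(d-1)+(p+1)$, we get
\[
S_p(M)^t=\int_{S^{d-1}}\big(R_p(x)\,S_{p+1}(M\cap x^\perp)\big)^t\,d\sigma(x).
\]
Let $q$ be this integrand divided by $S_p(M)^t$, a probability density on the sphere. Differentiating in $p$ and using the induction hypothesis,
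\begin{align*}
t^2\,\partial_p\log S_p(M)&=\int q\log q\,d\sigma+t^2\int q\,\partial_p\log\big(R_p(x)S_{p+1}(M\cap x^\perp)\big)\,d\sigma\\
&\ge\int q\,\big(\log q-\cH_f+\cH_0\big)\,d\sigma
\ \ge\ -\log\int e^{\cH_f-\cH_0}\,d\sigma .
\end{align*}
The last step is Jensen's inequality. The right-hand side is non-negative by Proposition~\ref{prop:entropy}.

Next we compare $S_1$ and $S_2$. Both are $SL_d$-invariant, so we may assume that $\int_Mx\otimes x\,dx$ is a multiple of the identity. The integral of $\det^2$ over $M^d$ is $d!\det\int_Mx\otimes x\,dx$, so polar coordinates give
\[
S_2(M)=\|\rho_M\|_{L^{d+2}(\sigma)}^d.
\]
The integral of $|\det|$ over $M^d$ is a constant multiple of the volume of the zonoid with support function $u\mapsto\int_M|\ip xu|\,dx$. The mean width of this zonoid is a constant multiple of $\int\rho_M^{d+1}d\sigma$. By the inequalities of Urysohn and H\"older,
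\[
S_1(M)\le\|\rho_M\|_{L^{d+1}(\sigma)}^d\le S_2(M).
\]
Equality throughout forces $\rho_M$ to be constant. So $S_1(M)=S_2(M)$ only if $M$ is an ellipsoid.

Finally, suppose that $S_k(M)=S_{k+1}(M)$ with $k\ge2$. Then $S_p(M)$ is constant on $[k,k+1]$. It is real-analytic for $p>0$, so $S_1(M)=S_2(M)$ and $M$ is an ellipsoid.
\end{proof}

\begin{remark}
For star bodies $L,M\subseteq\R^d$, consider the quantity
\[
\left(\frac{\int_L\int_M|\ip xy|^p\,dy\,dx}{\int_{B_2^d}\int_{B_2^d}|\ip xy|^p\,dy\,dx}\right)^{\frac1{d+p}}=\|\rho_LR_p\|_{L^t(\sigma)},
\]
which Lutwak and Zhang \cite{LZ} bounded from below. The same differentiation shows that it is non-decreasing on $[2,\infty)$. For convex $M$ and $L=M^\circ$, it tends to $1$ as $p\to\infty$. Hence ellipsoids maximize $\int_M\int_{M^\circ}|\ip xy|^p$ for every $p\ge2$. The case $p=2$ was conjectured by K.~Ball and proved by B\"or\"oczky, Patsalos and Saroglou \cite{BPS}.
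\end{remark}

\section{Inequalities}\label{sec:ineq}

Fix a convex body $K\subseteq\R^n$. For a subspace $E$ of dimension $j$, write
\[
\nu(E)=|P_{E^\perp}K|/\omega_{n-j},
\]
and write $\nu(u)=\nu(\R u)$ for unit vectors $u$. Given a star body $M\subseteq\R^n$, let $\Lambda M$ be the zonoid with support function
\[
h_{\Lambda M}(u)=\int_M|\ip xu|\,dx\Big/\int_{B_2^n}|x_1|\,dx.
\]

By \cite[\S5.3]{S}, the mixed volume $V(K[n-j],\Lambda M[j])$ is a constant multiple of the integral of $|x_1\wedge\dots\wedge x_j|\,\nu(\operatorname{span}\{x_1,\dots,x_j\})$ over $M^j$. Let $k=n-j$. We apply \eqref{BP} to this integral and to $|M|^j$, and determine the constants from $K=M=B_2^n$. This gives
\begin{align}
\frac{V(K[k],\Lambda M[j])}{\omega_n}&=\int_{G_{n,j}}\nu(E)\,S_{k+1}(M\cap E)^{n+1}\,dE,\label{mixed}\\
\Big(\frac{|M|}{\omega_n}\Big)^j&=\int_{G_{n,j}}S_k(M\cap E)^n\,dE.\label{volume}
\end{align}
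Two consecutive moments appear here. Theorem~\ref{thm:simplex} (or Busemann's inequality, when $k=0$) compares them:
\begin{equation}\label{step}
S_{k+1}(M\cap E)\ge S_k(M\cap E).
\end{equation}

\begin{proposition}\label{prop:top}
Let $0\le k\le n-2$ and $0<s\le n$. Then
\[
A_{n-1,s}(K)^{n-k}\ge A_{k,s}(K)\,A_n(K)^{n-k-1}.
\]
\end{proposition}

\begin{proof}
Let $j=n-k$ and $r=n(s+1)/s\ge n+1$. Define star bodies $M$ and $M'$ by
\[
\rho_M=\nu^{-s/n},\qquad\rho_{M'}^{\,n+1}=\rho_M^{\,r}=\nu^{-s-1}.
\]
For $s=n$, both are the same dilate of $(\Pi K)^\circ$. Put
\[
I=\int\nu^{-s}\,d\sigma=A_{n-1,s}(K)^{-s},\qquad V_i=V(K[n-i],\Lambda M'[i])/\omega_n.
\]
Then $|M|/\omega_n=I$ and $V_0=A_n(K)$. By \eqref{mixed} for lines, $V_1=\int\nu\rho_{M'}^{n+1}d\sigma=I$.

In polar coordinates, $S_{k+1}(M\cap E)^{n+1}$ is the mean of $\prod_{i=1}^j\rho_M(u_i)^{n+1}$ with respect to a probability measure on $j$-tuples of unit vectors in $E$. This measure does not depend on $M$. So Jensen's inequality and \eqref{step} give
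\begin{equation}\label{sections}
S_{k+1}(M'\cap E)^{n+1}\ge S_{k+1}(M\cap E)^r\ge S_k(M\cap E)^r.
\end{equation}
By \eqref{volume}, H\"older's inequality, \eqref{sections} and \eqref{mixed},
\begin{align*}
I^j=\int S_k(M\cap E)^n\,dE
&\le\Big(\int\nu(E)S_k(M\cap E)^r\,dE\Big)^{\frac s{s+1}}\Big(\int\nu(E)^{-s}\,dE\Big)^{\frac1{s+1}}\\
&\le\big(V_j/A_{k,s}(K)\big)^{\frac s{s+1}}.
\end{align*}
By the Alexandrov--Fenchel inequality, the positive sequence $(V_i)$ is log-concave. Hence
\begin{equation}\label{AF}
V_1^j\ge V_j\,V_0^{j-1}.
\end{equation}
Together these give $I^j\ge I^{j(s+1)/s}A_{k,s}(K)A_n(K)^{j-1}$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality is the case $s=n$ of Proposition~\ref{prop:top}. Ellipsoids give equality by affine invariance.

Suppose that equality holds. By continuity, equality holds in \eqref{sections} for every $E\in G_{n,j}$. By Theorem~\ref{thm:simplex}, every section $M\cap E$ is an ellipsoid. As $j\ge2$, the gauge of $M$ satisfies the parallelogram law, so $M$ is an ellipsoid. Since $\Pi(TK)=T^{-t}\Pi K$ for $T\in SL_n$, we may assume that $M$ is a ball. Then $\nu$ is constant on the sphere, and $\Lambda M$ is a ball.

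Equality also holds in \eqref{AF}, which forces $V_1^2=V_0V_2$. By Bol's theorem \cite[\S7.6]{S}, $K$ is homothetic to a tangential body of a ball. After a homothety we therefore have $B_2^n\subseteq K$ and $V(K[n-1],B_2^n)=|K|$. Thus $h_K\ge1$, and the surface area measure $S_K$ vanishes on the open set $U=\{u\in S^{n-1}:h_K(u)>1\}$.

Let $\lambda\ge1$ be the constant value of $\nu$, and let $S_B$ be the surface area measure of $B_2^n$. The cosine transform is injective on even measures, so
\[
S_K(\cdot)+S_K(-\,\cdot)=2\lambda S_B.
\]
Hence $S_K=2\lambda S_B$ on $-U$. In particular, the open set $U\cap(-U)$ is empty, so $h_K=1$ on $-U$. The surface area measure is locally determined by the support function, so $S_K=S_B$ on $-U$. These two statements are compatible only if $U$ is empty. Thus $K=B_2^n$.
\end{proof}

The same computation gives a mixed version of the Busemann--Petty centroid inequality, which is its case $k=0$. Let $\Gamma M=(\omega_n/|M|)\Lambda M$ be the centroid body of $M$, normalized so that $\Gamma B_2^n=B_2^n$.

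\begin{corollary}
Let $K$ be a convex body and $M$ a star body in $\R^n$. For $0\le k\le n-1$,
\[
V(K[k],\Gamma M[n-k])\ge\omega_n\,A_k(K)\Big(\frac{|M|}{\omega_n}\Big)^{\frac{n-k}n}.
\]
\end{corollary}

\begin{proof}
Let $j=n-k$. By \eqref{volume}, H\"older's inequality, \eqref{step} and \eqref{mixed},
\[
\Big(\frac{|M|}{\omega_n}\Big)^{j(n+1)/n}A_k(K)\le\frac{V(K[k],\Lambda M[j])}{\omega_n}.
\]
Now divide by $(|M|/\omega_n)^j$.
\end{proof}

\section{Flag manifolds and moments}\label{sec:flag}

Fix $l\le n$ and $k\le l-2$, and let $j=l-k$. For $E\in G_{n,l}$, write $K_E=P_EK$ and $b(E)=|K_E|/\omega_l$. The quantities $A_{i,s}(K_E)$ are computed in $E$. Applied in $E$, Proposition~\ref{prop:top} says that
\begin{equation}\label{inE}
A_{l-1,s}(K_E)^{-s}\le\big(A_{k,s}(K_E)^{-s}\big)^{1/j}\big(b(E)^{-s}\big)^{(j-1)/j},\qquad0<s\le l.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
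For $i\le l$ we have $A_{i,s}(K)^{-s}=\int_{G_{n,l}}A_{i,s}(K_E)^{-s}\,dE$. Integrate \eqref{inE} over $E$ and apply H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
Integrating first over the smaller subspace in the flag, we get, for $1\le i<l$,
\[
\widehat\Phi_{(i,l)}(K)^{-ln}=\int_{G_{n,l}}b(E)^{-(n-i)}A_{i,l}(K_E)^{-l}\,dE,
\qquad
\widehat\Phi_{(l)}(K)^{-ln}=\int_{G_{n,l}}b(E)^{-n}\,dE.
\]
Take $s=l$ in \eqref{inE} and multiply by $b(E)^{-(n-l+1)}$. Since $1-l/j=-k/j$, the result can be written as
\[
b(E)^{-(n-l+1)}A_{l-1,l}(K_E)^{-l}\le\big(b(E)^{-(n-k)}A_{k,l}(K_E)^{-l}\big)^{1/j}\big(b(E)^{-n}\big)^{(j-1)/j}.
\]
Integration and H\"older's inequality give the stated inequality.

If equality holds, then by continuity equality holds in \eqref{inE}, with $s=l$, for every $E$. By Theorem~\ref{thm:main}, all $l$-dimensional projections of $K$ are ellipsoids. Hence $K$ is an ellipsoid \cite[\S3.1]{GarB}. The converse follows from the affine invariance of flag quermassintegrals \cite{DPP}.
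\end{proof}

\end{document}
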